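\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\cc}{\mathbf c}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Rough wave equations outside convex obstacles]
{Strichartz estimates for rough time dependent wave equations outside convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Strichartz estimates without loss, in all dimensions and for all non-endpoint exponents, for wave equations with time dependent $C^{1,1}$ coefficients on domains whose boundary is concave in null directions. The curvature of the boundary may vanish in an arbitrary way, and both Dirichlet and Neumann conditions are allowed. This supplies the local estimate which Metcalfe and Tataru assumed in their global theory for exterior domains.
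\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to show that a convex obstacle causes no loss in the Strichartz estimates for wave equations with time dependent $C^{1,1}$ coefficients. On the H\"older scale, this much regularity is needed even when there is no obstacle. The convexity need not be strict, and the boundary condition may be of Dirichlet or Neumann type. For asymptotically flat operators we deduce global-in-time estimates.

Let $n\ge2$, and write $\nabla$ for the space-time gradient. Solutions of $\Box u=f$ in $\R\times\R^n$ satisfy
\begin{equation}\label{str}
\||D_x|^{-\rho_1}\nabla u\|_{L^{p_1}L^{q_1}}\lesssim
\|\nabla u(0)\|_{L^2}+\||D_x|^{\rho_2}f\|_{L^{p_2'}L^{q_2'}}
\end{equation}
whenever both triples $(\rho_i,p_i,q_i)$ obey
\[
\rho=\frac n2-\frac nq-\frac1p,\qquad
\frac2p+\frac{n-1}q\le\frac{n-1}2,\qquad 2<p\le\infty,\quad 2\le q<\infty .
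\]
We call such triples \emph{admissible}, and \emph{sharp} if the second relation is an equality. The sharp estimates imply the others by Sobolev embedding. See \cite{Str77} and \cite{KT} for the history and for the endpoint $p=2$, which we do not consider here.

For variable coefficients and no boundary, the local-in-time theory is well developed. Smooth coefficients were treated in \cite{MSS}. For $C^{1,1}$ coefficients the estimates are due to Smith \cite{Sm98} when $n=2,3$ and to Tataru \cite{T2,T3} in general. They fail for $C^s$ coefficients with $s<2$, see \cite{SS94,ST}.

With a boundary, the basic result is that of Smith and Sogge \cite{SS95}. It gives the sharp estimates for smooth, time independent coefficients, a strictly concave boundary and the Dirichlet condition, and it rests on the Melrose--Taylor parametrix. Blair \cite{Bl} allowed smooth time dependent coefficients and the Neumann condition, still with strict concavity. He used localized energy estimates in collars of the boundary, together with the trace estimates of \cite{T1}, and obtained the triples which are not sharp. For degenerate curvature there are results in special geometries, such as the exterior of a cylinder \cite{II}. On general domains only a smaller range of exponents is available \cite{BLP,BSS}, and Ivanovici \cite{Iv} showed that gliding rays destroy some of the sharp estimates when $2\le n\le4$. Moreover, the pointwise dispersive estimate fails even outside a ball when $n\ge4$, see \cite{IL}.

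Global-in-time estimates outside strictly convex obstacles were derived from \cite{SS95} in \cite{SS00,Bu,Me}. Metcalfe and Tataru \cite{MT}, building on \cite{MT2}, carried out this passage for time dependent, long range $C^2$ perturbations. In that generality they had to assume the local estimate. Their unconditional result relies on \cite{SS95}, and so it requires the coefficients to be time independent near the obstacle. We prove the local estimate for their whole class of coefficients.

We now state our hypotheses. Let $M\subset\R^n$ be a domain with compact $C^{2,1}$ boundary, for instance the exterior of an obstacle $\Omega$. Let $\ell$ be a defining function for $\p M$ which is positive in $M$. With $D_0=D_t$, set
\[
P=D_\alpha a^{\alpha\beta}(t,x)D_\beta+b^\alpha(t,x)D_\alpha+c(t,x).
\]
The matrix $a$ is real and symmetric, and on $\R^{1+n}$ we assume
\begin{equation}\label{coeff}
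\begin{gathered}
\|a\|_{W^{2,\infty}}+\|b\|_{L^\infty}+\|c\|_{L^\infty}\le C_0,\\
a^{00}\le-C_0^{-1},\qquad (a^{ij})_{1\le i,j\le n}\ge C_0^{-1}.
\end{gathered}
\end{equation}
We study the problem
\begin{equation}\label{eq}
Pu=f\ \text{ in }\R\times M,\qquad u[0]:=(u,\p_tu)(0)=(u_0,u_1),
\end{equation}
with either $u=0$ or $a^{\alpha\beta}\p_\alpha\ell\,\p_\beta u=0$ on $\R\times\p M$. The energy space $\E$ is $H_0^1(M)\times L^2(M)$ in the first case and $H^1(M)\times L^2(M)$ in the second. For data in $\E$ and $f\in L^1L^2$ there is a unique weak solution, forward and backward in time, and the multiplier $\p_tu$ gives
\begin{equation}\label{energy}
\sup_{0\le t\le1}\|u[t]\|_\E^2\lesssim\|u[0]\|_\E^2+\int_0^1|\la f,\p_tu\ra_{L^2(M)}|\,dt .
\end{equation}
In the Strichartz norms, $\nabla u$ is extended by zero outside $M$, while $f$ may be extended in any way.

We use the same letter for a symmetric matrix and its quadratic form, and write $H_a$ for the Hamilton field of $a$.

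\begin{definition}
The boundary is null concave for $P$ if $H_a^2\ell\ge0$ at every point of $T^*\R^{1+n}$ at which $\ell=H_a\ell=a=0$.
\end{definition}

For $P=\Box$ this holds outside every convex obstacle. For a static metric it says that the boundary is weakly geodesically concave. The condition is invariant under changes of coordinates, so it also covers moving obstacles once they are brought to rest by a change of variables. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$. Assume \eqref{coeff}, and assume that the boundary is null concave for $P$. Then for any two admissible triples, and for either boundary condition, the solution of \eqref{eq} satisfies
\[
\|\la D_x\ra^{-\rho_1}\nabla u\|_{L^{p_1}L^{q_1}([0,1]\times\R^n)}\lesssim
\|u[0]\|_\E+\|\la D_x\ra^{\rho_2}f\|_{L^{p_2'}L^{q_2'}([0,1]\times\R^n)} .
\]
The constant depends only on $M$, $C_0$ and the exponents.
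\end{theorem}

Compared with \cite{SS95}, the theorem removes smoothness, time independence, strictness of the concavity, and the restriction to the Dirichlet condition. To our knowledge, apart from special geometries, the literature does not contain the sharp estimates under any one of these four relaxations.

For the global estimates, let $n\ge3$ and $M=\R^n\setminus\overline\Omega$ with $\Omega$ smooth and bounded, and impose the Dirichlet condition. Let $m=\operatorname{diag}(-1,1,\dots,1)$ and $A_j=\R\times\{x\in M:2^j\le\la x\ra\le2^{j+1}\}$. The decay hypothesis of \cite{MT} is
\begin{multline}\label{decay}
\sum_{j\ge0}\sup_{A_j}\Bigl(\la x\ra^2\bigl(|\nabla^2a|+|\nabla b|+|c|\bigr)\\
+\la x\ra\bigl(|\nabla a|+|b|\bigr)+|a-m|\Bigr)\le\epsilon_0 .
\end{multline}
We quote two results which hold under \eqref{decay}. By \cite[Theorem 5]{MT}, for any $\epsilon_0$, the estimate \eqref{str} holds globally for \eqref{eq} if it holds on unit time intervals and $P$ satisfies the localized energy estimates of \cite[Definition 2]{MT}. By \cite[Theorem 3]{MT}, those localized energy estimates hold if $\Omega$ is star-shaped and $\epsilon_0$ is small. We obtain:

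\begin{theorem}\label{global}
Let $n\ge3$. Assume \eqref{coeff} and \eqref{decay}, that the boundary is null concave for $P$, and that $P$ satisfies the localized energy estimates of \cite{MT}. Then solutions of the Dirichlet problem \eqref{eq} satisfy \eqref{str} globally in time, for any two admissible triples.
\end{theorem}

If the principal curvatures of $\Omega$ are positive, null concavity is stable under $C^1$ small perturbations of $m$. Hence no hypothesis beyond smallness remains in this case.

\begin{corollary}
Let $n\ge3$, and let $\Omega$ be smooth, bounded and convex, with positive principal curvatures. If \eqref{decay} holds with $\epsilon_0$ sufficiently small, then solutions of the Dirichlet problem \eqref{eq} satisfy \eqref{str} globally in time, for any two admissible triples. The same is true for every smooth, bounded, convex $\Omega$ whose boundary is null concave for $P$.
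\end{corollary}

The proof of Theorem \ref{main} uses no parametrix for the boundary problem. We extend a reflected wave of frequency $\lambda$ across the boundary, into a layer of thickness $\lambda^{-1/2}$. The extension solves the boundaryless equation up to two error terms. We control them by scale invariant localized energy estimates, one for reflected waves and one for boundaryless waves. These estimates are square summable over the angle of incidence, which is what allows sharp exponents. It follows that the extension has bounded $2$-variation with respect to the boundaryless flow, and the estimates of Smith and Tataru transfer to it.

Several of the tools have a history. The use of localized energy to absorb errors goes back to Kato \cite{Ka} and underlies \cite{MT2,Bl}. Reflection of the metric was used in \cite{SS07,BSS}. The phase space computation is a version of those in \cite{T2,Sm06}. Bounded multipliers with positive commutator for repulsive potentials appear in \cite{La}, and functions of the dilation generator are used in this way in \cite{So}. Our extension operator is of Seeley type \cite{Se}, with an additional moment condition of order $-1$.

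Section \ref{red} reduces the problem to a half space. The two localized energy estimates are proved in Section \ref{le}. In Section \ref{st} we construct the extension and prove Theorems \ref{main} and \ref{global}.

\section{Reduction to a half space}\label{red}

Fix $X_0\in\R\times\p M$. All constants below are uniform in $X_0$. We write $X=(t,x)$ for the original coordinates. The new ones are $(z,y)$, where $z=(z_0,\dots,z_{n-1})$, with dual variables $\Xi=(\zeta,\eta)$. The indices $j,l$ refer to $z$. An unmarked norm is an $L^2$ norm.

\subsection{Coordinates}
Geodesic normal coordinates would lose derivatives, but an approximate version does not.

\begin{lemma}\label{coord}
For every small $\epsilon>0$ there are a $C^{2,1}$ diffeomorphism $\Phi:X\mapsto(z,y)$ of $\R^{1+n}$, affine outside a compact set, and a symmetric matrix $g\in W^{2,\infty}(\R^{1+n})$ with the following properties.
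\begin{enumerate}
\item[(i)] $\Phi(X_0)=0$, the matrix $d\Phi(X_0)$ is independent of $\epsilon$, and $|d\Phi-d\Phi(X_0)|\le\epsilon$. Near $X_0$, the map $\Phi$ takes $\R\times M$ to $\{y>0\}$ and $a$ to a positive multiple of $g$.
\item[(ii)] $|g-m|\le\epsilon$, and with $r\in W^{2,\infty}$, $k\in W^{1,\infty}$,
\begin{equation}\label{normal}
g^{yy}=1,\qquad g^{yj}=O(y^2),\qquad g^{jl}=-r^{jl}(z)-yk^{jl}(z)+O(y^2).
\end{equation}
\item[(iii)] $k(z,\zeta)\ge0$ whenever $r(z,\zeta)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Flatten the boundary and divide $a$ by $a^{yy}>0$. On $y=0$ define
\[
Z_1^j=-a^{yj}\in C^{1,1},\qquad Z_2^j=-\p_ya^{yj}-a^{yl}\p_lZ_1^j\in C^{0,1}.
\]
Let $F^{[y]}$ be the mollification of $F(z)$ at scale $|y|$ by an even kernel, and set
\[
Z^j=z_j+y(Z_1^j)^{[y]}+\tfrac12y^2(Z_2^j)^{[y]}.
\]
Each derivative beyond those available for $Z_1$ or $Z_2$ costs a factor $|y|^{-1}$. Thus $Z\in C^{2,1}$, and $\p_yZ=Z_1$, $\p_y^2Z=Z_2$ on $y=0$. The $C^{1,1}$ function $a(dy,dZ^j)=\p_yZ^j+a^{yl}\p_lZ^j$ then vanishes on $y=0$ together with its $y$ derivative. In the coordinates $(Z,y)$ we therefore obtain a $C^{1,1}$ matrix $g$ satisfying \eqref{normal}. On $y=0$ we have $H_gy=2\eta$ and $H_g^2y=2k$, so (iii) is the null concavity.

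An affine change of $Z$ gives $\Phi(X_0)=0$ and $g(0)=m$. Now cut off the nonlinear part of $\Phi$ outside a small ball. Finally, replace $g$ by $g(\pi(z_0),\dots,\pi(z_{n-1}),\pi(y))$, where $\pi\in C_c^\infty(\R)$ has small range and is the identity near $0$. This preserves \eqref{normal} and (iii).
\end{proof}

Since $dt$ is not null for $a$, we can fix a small $\delta>0$ such that, for all small $\epsilon$ and all $X$,
\begin{equation}\label{cone}
|m(\Xi)|\le2\delta|\Xi|^2\quad\Longrightarrow\quad
\text{the spatial part of $d\Phi(X)^T\Xi$ has size}\approx|\Xi| .
\end{equation}
We then fix $\epsilon\ll\delta$. Note that the level sets of $z_0$ and $t$ differ in general.

Let $G=D_\alpha g^{\alpha\beta}D_\beta$. Let $\tilde G$ be the operator of the same form obtained by reflecting from $y>0$, with $g^{yj}$ odd in $y$ and the other entries even. By \eqref{normal}, its coefficients are Lipschitz.

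\subsection{Frequency localization}
Let $\lambda$ be large. A \emph{$\lambda$-wave} is an $L^2$ function on $\R^{1+n}$ with Fourier support in $|\Xi|\lesssim\lambda$. Its free and reflected norms are
\[
\|v\|_F=\|v\|+\lambda^{-1}\|Gv\|,\qquad \|u\|_R=\|u\|+\lambda^{-1}\|\tilde Gu\|.
\]
If $Q$ is convolution with a Schwartz kernel at scale $\lambda^{-1}$, its commutator with a Lipschitz function has norm $O(\lambda^{-1})$ on $L^2$. Hence
\begin{equation}\label{comm}
\|[G,Q]f\|+\|[\tilde G,Q]f\|\lesssim\lambda^{-1}\|\nabla^2f\|+\|\nabla f\|.
\end{equation}
In particular, $\lambda$-waves satisfy $\|\p_yv\|_F\lesssim\lambda\|v\|_F$ and $\|\p_yu\|_R\lesssim\lambda\|u\|_R$.

Fix a smooth homogeneous multiplier of order zero, even in $\eta$, which equals $1$ where $|m(\Xi)|\le\delta|\Xi|^2$ and $0$ where $|m(\Xi)|\ge2\delta|\Xi|^2$. It splits any function into a part near the cone and an elliptic part, $f=f^c+f^e$. Suppose that one of $|\Xi|$, $|\zeta_0|$, $|(\zeta_1,\dots,\zeta_{n-1},\eta)|$ is $\approx\lambda$ on the Fourier support of $f\in H^2$. Then $f^c$ has Fourier support in
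\[
\Gamma_\lambda=\{|\Xi|\approx\lambda,\ |m(\Xi)|\le2\delta|\Xi|^2\},
\]
and
\begin{equation}\label{split}
\|Gf^c\|+\|f^e\|_{H^2}\lesssim\|Gf\|+\lambda^{-1}\|f\|_{H^2}.
\end{equation}
Indeed, $f^c=Qf$ with $Q$ as above, so \eqref{comm} bounds $Gf^c$ and $Gf^e$. Also
\[
\delta\|\nabla^2f^e\|\lesssim\|m(D)f^e\|\lesssim\|Gf^e\|+C\|\nabla f^e\|+\epsilon\|\nabla^2f^e\|,
\]
and the last term is absorbed. The same proof gives \eqref{split} for $\tilde G$. The constants implicit in these frequency localizations will be enlarged a bounded number of times.

\subsection{The operator in the boundary layer}
Throughout, $h=\lambda^{-1/2}$. We first make $k$ nonnegative in all directions by adding a multiple of $r$. This is a form of Finsler's lemma.

\begin{lemma}\label{finsler}
We have $k\ge-C|r|$. Moreover, there is a real function $\mu(z)$ such that
\[
\kappa:=k+\mu r+Ch|\zeta|^2\ge0,\qquad
|\mu|+|\kappa^{jl}|+h|\nabla\mu|+h|\nabla\kappa^{jl}|\lesssim1 .
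\]
\end{lemma}

\begin{proof}
Fix $z$, and let $r(\zeta)>0>r(\zeta')$. The span of $\zeta,\zeta'$ has a basis $e_1,e_2$ of null vectors for $r$. On this span, for some constant $c$,
\[
(k-cr)(s_1e_1+s_2e_2)=k(e_1)s_1^2+k(e_2)s_2^2\ge0 .
\]
Hence $-k(\zeta)/r(\zeta)\le-k(\zeta')/r(\zeta')$. It follows that $\mu_0(z)=\sup_{r>0}(-k/r)$ is a bounded Borel function with $k+\mu_0r\ge0$. Take $\mu$ to be its average at scale $h$ against a smooth nonnegative kernel, and use that $k$ and $r$ are Lipschitz.
\end{proof}

We define
\[
L=D_y(1+\mu y)D_y-D_jr^{jl}D_l-yD_j\kappa^{jl}D_l .
\]
By \eqref{normal} and Lemma \ref{finsler}, for $|y|\lesssim h$ we have pointwise
\begin{equation}\label{model}
\begin{split}
\bigl|Gf-(D_y^2-r^{jl}D_jD_l-yk^{jl}D_jD_l)f\bigr|&\lesssim|\nabla f|+\lambda^{-1}|\nabla^2f|,\\
|Lf-(1+\mu y)Gf|&\lesssim|\nabla f|+\lambda^{-1}|\nabla^2f| .
\end{split}
\end{equation}

\section{The localized energy estimates}\label{le}

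Let $\Lambda=\frac12(yD_y+D_yy)$, so that $e^{is\Lambda}f(y)=e^{s/2}f(e^sy)$. This operator is self-adjoint on each half line, and it commutes with all operators in $z$. The weight $\la\Lambda\ra^{-1}$ selects the part of a wave which is within one normal wavelength of $y=0$. Set
\[
B=|y|^{1/2}(\kappa^{jl})^{1/2}\nabla_z,\qquad
\hat\gamma(\sigma)=\int\gamma(s)e^{is\sigma}\,ds .
\]
Fix an even $\chi\in C_c^\infty(-21,21)$ which equals $1$ on $[-20,20]$. For any cutoff $\vartheta$ we write $\vartheta_h(y)=\vartheta(y/h)$. This section is devoted to the following result.

\begin{theorem}\label{LE}
{\rm(a)} If $u$ is a $\lambda$-wave which is even or odd in $y$, then
\[
\|\la\Lambda\ra^{-1}\p_y(\chi_hu)\|_{L^2(y>0)}
+\|\la\Lambda\ra^{-1}B(\chi_hu)\|_{L^2(y>0)}\lesssim\lambda^{1/2}\|u\|_R .
\]
{\rm(b)} Let $\gamma\in C_c^\infty(\R)$ be real and even, with $\hat\gamma\ge0$ and $\hat\gamma(0)=0$. If $v$ is any $\lambda$-wave, then
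\[
\|\la\Lambda\ra^{-3}\p_y(\chi_hv)\|_{L^2(y<0)}
+\|\hat\gamma(\Lambda)^{1/2}B(\chi_hv)\|_{L^2(y<0)}\lesssim\lambda^{1/2}\|v\|_F .
\]
\end{theorem}

From now on, $O_2(K)$ denotes a function whose $L^2$ norm is $\lesssim K$, and $\|f\|_{(s)}=\|\la hD_y\ra^sf\|$.

\subsection{Analysis at the edge of the layer}
We first control the errors which come from $\chi_h$. On $\R^d$, with variables temporarily called $(z,\zeta)$, define
\[
T_\phi f(z,\zeta)=(2\pi h)^{-d/2}\int e^{-i\zeta\cdot w}\phi(w/h)f(z+w)\,dw .
\]
Fix a real $\phi\in C_c^\infty((-1,1)^d)$ which is a tensor product of functions with unit $L^2$ norm. Then $T=T_\phi$ is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$.

\begin{lemma}\label{fbi}
Let $\mathfrak a^{jl}(z)$ be a real symmetric matrix, and suppose that $\|\nabla^if\|\lesssim\lambda^i$ for $i\le2$. Then
\begin{align*}
T(\mathfrak a^{jl}D_jD_lf)&=\mathfrak a(z,\zeta)Tf+O_2(\lambda^{3/2})
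&&\text{if }\mathfrak a\in W^{1,\infty},\\
T(\mathfrak a^{jl}D_jD_lf)&=(-iH_{\mathfrak a}-\mathfrak a)Tf+O_2(\lambda)
&&\text{if }\mathfrak a\in W^{2,\infty}.
\end{align*}
\end{lemma}

\begin{proof}
We have the identities
\[
D_{z_j}T_\phi=T_\phi D_j=\zeta_jT_\phi+ih^{-1}T_{\p_j\phi},\qquad
i\p_{\zeta_j}T_\phi=hT_{w_j\phi}.
\]
Expand $\mathfrak a^{jl}(z+w)$ at $w=0$. By Plancherel's theorem in $\zeta$, a remainder $O(|w|^N)$ contributes $O_2(h^N\lambda^2)$. The case $N=1$ gives the first formula. For the second take $N=2$. Writing $D_z=\zeta+(D_z-\zeta)$, the constant term contributes
\[
\bigl(\mathfrak a+\p_\zeta\mathfrak a\cdot(D_z-\zeta)\bigr)Tf+O_2(h^{-2})
=(\p_\zeta\mathfrak a\cdot D_z-\mathfrak a)Tf+O_2(\lambda).
\]
The linear term contributes $i\p_z\mathfrak a\cdot\p_\zeta Tf+O_2(\lambda)$.
\end{proof}

The next estimate expresses that a ray crosses the layer a bounded number of times.

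\begin{lemma}\label{edge}
Let $\vartheta\in C_c^\infty(\R)$, and let $v$ be a $\lambda$-wave. Then $\|\vartheta_hv\|_{(1/2)}\lesssim\|v\|_F$. If $\supp\vartheta\subset[3,\infty)$, then also $\|\vartheta_hv\|_{(1/2)}\lesssim\|v\|_R$.
\end{lemma}

\begin{proof}
Normalize the right side to be $1$, and apply $T$ in all $1+n$ variables. Lemma \ref{fbi} gives
\begin{equation}\label{transport}
gTv=O_2(\lambda^{3/2}),\qquad (H_g-ig)Tv=O_2(\lambda).
\end{equation}
In the second case this holds for $y\ge h$, where the window sees only the half space on which $G=\tilde G$.

Put $\tilde y=y/h$, $\tilde\eta=h\eta$ and $\varrho=(1+\tilde y^2+\tilde\eta^2)^{1/2}$. For $|\Xi|\lesssim\lambda$, \eqref{normal} gives
\[
\lambda^{-1}H_g\tilde y=2\tilde\eta+O(|\tilde y|),\qquad
\lambda^{-1}H_g\tilde\eta=h^3k+O(|\tilde y|).
\]
Since $k\ge-C|r|$ and $r=\eta^2-g+O(|y|\lambda^2)$, the second expression is at least $-C(\varrho+h^3|g|)$. Both first derivatives of $\tilde\eta/\varrho$ are bounded by $\varrho^{-1}$, and its $\tilde\eta$ derivative is nonnegative. Therefore
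\[
\lambda^{-1}H_g(\tilde\eta/\varrho)\ge-C(1+h^3|g|).
\]
Let $\Theta\ge0$ be smooth and nondecreasing, with $\Theta'$ compactly supported and $\Theta'\ge1$ within distance $1$ of $\supp\vartheta$. In the second case take $\Theta=0$ on $(-\infty,1]$. Let $\chi_0\ge0$ be a bump function which equals $1$ on a large ball. The bounded function $\mathfrak e=\chi_0(\Xi/\lambda)\Theta(\tilde y)\tilde\eta/\varrho$ then satisfies
\[
\lambda^{-1}H_g\mathfrak e\ge c\,\chi_0\Theta'(\tilde y)\la\tilde\eta\ra-C(1+h^3|g|)\one_{\supp\Theta}(\tilde y).
\]
Integrate this against $|Tv|^2$. The field $H_g$ is divergence free, and \eqref{transport} bounds $\lambda^{-1}H_g|Tv|^2$ and $h^3|g||Tv|^2$ in $L^1$. The region where $\chi_0\ne1$ is negligible, by the frequency localization of $v$. Hence
\[
\int\Theta'(y/h)\la h\eta\ra|Tv|^2\,dz\,dy\,d\Xi\lesssim1 .
\]
Let $\phi_{y_0}(y)$ be the $L^2$ normalized one dimensional window centered at $y_0$. The last integral equals $\int\Theta'(y_0/h)\|\phi_{y_0}v\|_{(1/2)}^2\,dy_0$. Now write $\vartheta_hv=\int\vartheta_h\phi_{y_0}^2v\,dy_0$. Multiplication by $\vartheta_h\phi_{y_0}$ has norm $O(h^{-1/2})$ for $\|\cdot\|_{(1/2)}$, and $y_0$ ranges over a set of measure $O(h)$. The Cauchy--Schwarz inequality finishes the proof.
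\end{proof}

\subsection{A one dimensional smoothing estimate}
The first bound in Theorem \ref{LE}(b) will be reduced to the following lemma. When $E=0$ it is a variant of the smoothing estimates of \cite{KPV}. The point is that nothing about $E$ matters except its sign.

\begin{lemma}\label{stark}
Let $J=[0,s_0]\subset[0,1]$, and let $E:J\to[0,\infty)$ be continuous. Suppose that $U\in C^1(J;H^2(\R))$ is supported in $|y|\le21$ and solves
\[
i\p_sU=D_y^2U-yE(s)U+F .
\]
Then, with an absolute constant,
\[
\|\la\Lambda\ra^{-3}\p_yU\|_{L^2(J\times\R)}\lesssim\|U(0)\|+\|F\|_{L^2(J;H^{-1/2})}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to traces.}
Let $\mathcal B$ be the set of $\psi\in C^2(\R)$ which are supported in $[1/2,2]$ and have $\|\psi\|_{C^2}\le1$. For $\theta\in\pm2^\Z$ set
\[
f_\theta^\sharp=\sup_{\psi\in\mathcal B}|(\psi(D_y/\theta)f)(0)|.
\]
The operator $\mathcal Hf(y)=\int_0^1(1-\tau)^2f(\tau y)\,d\tau$ is the function
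\[
2\bigl[(i\Lambda+\tfrac12)(i\Lambda+\tfrac32)(i\Lambda+\tfrac52)\bigr]^{-1}
\]
of $\Lambda$, so $\|\mathcal Hf\|\approx\|\la\Lambda\ra^{-3}f\|$. Also
\[
\mathcal H\p_yf(y)=\frac1{2\pi y}\int\mathfrak h(y\eta)\hat f(\eta)\,d\eta,\qquad
\mathfrak h(\tau)=-1+\frac{2(1+i\tau-e^{i\tau})}{\tau^2},
\]
where $\hat f$ is the usual Fourier transform. The functions $\mathfrak h$, $\tau\mathfrak h'$ and $\tau^2\mathfrak h''$ are $O(\min(1,|\tau|))$. A dyadic decomposition in $\eta$ therefore gives
\[
|\mathcal H\p_yf(y)|\lesssim\sum_\theta\min(|\theta|,|y|^{-1})f_\theta^\sharp .
\]
The functions $|\theta|^{-1/2}\min(|\theta|,|y|^{-1})$ have inner products $O(|\theta/\theta'|^{1/4})$ for $|\theta|\le|\theta'|$. Thus $\|\la\Lambda\ra^{-3}\p_yf\|^2\lesssim\sum|\theta|(f_\theta^\sharp)^2$, and it suffices to prove
\begin{equation}\label{tiles}
\int_J\sum_\theta|\theta|\bigl(U(s)_\theta^\sharp\bigr)^2ds\lesssim\|U(0)\|^2+\|F\|_{L^2H^{-1/2}}^2 .
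\end{equation}

\emph{Step 2: the kernel.}
Let $V(s)=\int_0^sE$, which is nondecreasing. The unitary propagator $\mathcal U(s)$ is given by
\[
\widehat{\mathcal U(s)f}(\eta+V(s))=\exp\Bigl(-i\int_0^s(\eta+V)^2\Bigr)\hat f(\eta).
\]
Choose a sign, a finite set of $\theta$ of that sign, a point $y_0\in\R$, and a measurable family $\psi_{s,\theta}\in\mathcal B$. Define $\mathcal T:L^2\to L^2(J;\ell^2)$ by
\[
\mathcal Tf(s,\theta)=|\theta|^{1/2}\bigl(\psi_{s,\theta}(D_y/\theta)\mathcal U(s)f\bigr)(y_0).
\]
Let $\mathcal T'$ be a second such operator. We claim that $\mathcal T$ is bounded, and that so are the two parts $s>s'$ and $s<s'$ of $\mathcal T\mathcal T'^*$, uniformly in all choices.

Up to a factor of constant modulus, the kernel of $\mathcal T\mathcal T'^*$ is
\[
K=|\theta\theta'|^{1/2}\int
\psi_{s,\theta}\Bigl(\frac{\eta+V(s)}\theta\Bigr)\,
\overline{\tilde\psi_{s',\theta'}\Bigl(\frac{\eta+V(s')}{\theta'}\Bigr)}\,e^{i\varphi(\eta)}\,d\eta,
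\]
where $\tilde\psi$ is the family defining $\mathcal T'$ and
\[
\varphi(\eta)=(y_0-y_0')\eta-\int_{s'}^s(\eta+V)^2 .
\]
Suppose first that $\theta,\theta'>0$, $s>s'$ and $y_0\le y_0'$. For $\pi=(s',\theta')$ set
\[
\xi_\pi(s)=\theta'+V(s)-V(s'),\qquad \Delta_\pi(s)=\int_{s'}^s\xi_\pi\ge\theta'(s-s').
\]
On the support of the integrand, $\eta+V$ is within a factor $2$ of $\xi_\pi$ throughout $[s',s]$. Hence $|\varphi'|\ge\Delta_\pi(s)$ and $|\varphi''|\le2\Delta_\pi(s)/\theta'$, while $\varphi'''=0$. Two integrations by parts give
\begin{equation}\label{kernel}
|K|\lesssim(\theta\theta')^{1/2}\,\theta'\,(1+\theta'\Delta_\pi(s))^{-2}\,
\one_{\{\xi_\pi(s)/4\le\theta\le4\xi_\pi(s)\}} .
\end{equation}
In Step 3 we show that the right side, restricted to $s>s'$, is a bounded kernel on $L^2(J;\ell^2)$.

By symmetry, the part $s<s'$ is bounded if $y_0\ge y_0'$. If both signs are negative, the same argument applies with time reversed. So for equal signs at least one of the two parts is bounded, and both are if $y_0=y_0'$. Taking $\mathcal T'=\mathcal T$ shows that $\mathcal T$ is bounded. For opposite signs one of the two parts vanishes, since $V$ is monotone. In every case the remaining part is the difference of $\mathcal T\mathcal T'^*$ and a bounded operator. This proves the claim.

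To obtain \eqref{tiles}, linearize the supremum and take $y_0=0$. The bound for $\mathcal T$ handles $U(0)$ and the low frequency part of $F$, which lies in $L^1L^2$. The rest of $F$ can be written, with a fixed bump $\psi$ and $F_\theta=\psi(D_y/\theta)F$, as
\[
\int\sum_{|\theta|\ge1}F_\theta(s,y_0')\,\psi(D_y/\theta)\delta_{y_0'}\,dy_0' .
\]
By Duhamel's formula and the claim, its contribution is bounded by
\[
\int\Bigl(\sum_{|\theta|\ge1}|\theta|^{-1}\|F_\theta(\cdot,y_0')\|_{L^2(J)}^2\Bigr)^{1/2}dy_0'
\lesssim\Bigl(\sum_{|\theta|\ge1}|\theta|^{-1}\|\la y\ra F_\theta\|^2\Bigr)^{1/2}.
\]
This is $\lesssim\|F\|_{L^2H^{-1/2}}$, because $F$ is supported in $|y|\le21$.

\emph{Step 3: a covering argument.}
Give $J\times2^\Z$, restricted to finitely many $\theta$, the measure $d\nu=\theta\,ds$. For $R\ge1$ and $\pi=(s_\pi,\theta_\pi)$ define
\begin{gather*}
\Sigma(\pi)=\{(s,\theta):s\ge s_\pi,\ \theta_\pi\Delta_\pi(s)\le R,\
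\xi_\pi(s)/4\le\theta\le4\xi_\pi(s)\},\\
\mathcal M_Rf(\pi)=\theta_\pi\int_{\Sigma(\pi)}|f|\,d\nu .
\end{gather*}
After conjugation by $\theta^{1/2}$, the transpose of the operator in \eqref{kernel} acts on $L^2(\nu)$ and is dominated by $\sum R^{-2}\mathcal M_R$, summed over dyadic $R\ge1$. So it suffices to show that $\mathcal M_R$ has norm $O(R)$ on $L^2(\nu)$.

Since $\Delta_\pi'=\xi_\pi$, we have $\nu(\Sigma(\pi))\lesssim R/\theta_\pi$. This gives the bound $O(R)$ on $L^\infty$. By interpolation, it remains to prove a weak type $(1,1)$ bound with constant $O(R)$.

Select points of $\{\mathcal M_Rf>\alpha\}$ successively. At each stage, among the points whose set $\Sigma$ is disjoint from those already selected, take one with the smallest $\theta$. The process stops, as each selected set carries a fixed amount of the mass of $|f|$. For every $\pi'$ in the level set there is then a selected $\pi$, with $\theta_\pi\le\theta_{\pi'}$, such that $\Sigma(\pi)$ and $\Sigma(\pi')$ share a point $(s,\theta)$. At that point
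\[
\theta_{\pi'}\le\xi_{\pi'}(s)\le16\xi_\pi(s),\qquad 0\le s-s_{\pi'}\le R\theta_{\pi'}^{-2}.
\]
Thus $s_{\pi'}$ is within $R\theta_{\pi'}^{-2}$ of $I_\pi(\theta_{\pi'})$, where
\[
I_\pi(\theta)=\{s\ge s_\pi:\ \theta_\pi\Delta_\pi(s)\le R,\ 16\xi_\pi(s)\ge\theta\}.
\]
This set is an interval, by monotonicity. The points $\pi'$ assigned to $\pi$ therefore lie in a set of $\nu$ measure at most
\[
\sum_{\theta\ge\theta_\pi}\theta\bigl(|I_\pi(\theta)|+2R\theta^{-2}\bigr)
\lesssim\int_{I_\pi(\theta_\pi)}\xi_\pi\,ds+\frac R{\theta_\pi}
\le\frac{2R}{\theta_\pi}\le\frac{2R}\alpha\int_{\Sigma(\pi)}|f|\,d\nu .
\]
Summing over the disjoint selected sets gives the weak type bound.
\end{proof}

\subsection{Analysis near the boundary and dilation multipliers}
Let $\gamma$ be real, even, Lipschitz and compactly supported. Our multiplier is
\[
A=\operatorname{p.v.}\int\frac{\gamma(s)}{\sinh(s/2)}\,e^{is\Lambda}\,ds .
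\]
Its kernel is compactly supported and differs from $2\gamma(0)/s$ by a bounded function. Hence $A$ is bounded on $L^2$. Also $\p_yA=A'\p_y$, where $A'$ has the extra factor $e^s$ in its kernel and is bounded too. By interpolation, $A$ is bounded for $\|\cdot\|_{(1/2)}$, uniformly in $h$. Since $\gamma$ is even,
\begin{equation}\label{trace}
Af|_{y=0}=\hat\gamma(0)f|_{y=0}.
\end{equation}

\begin{lemma}\label{virial}
Let $f\in H^2$ be supported in $|y|\le1$, and suppose that one of $\hat\gamma(0)$, $f|_{y=0}$, $\p_yf|_{y=0}$ vanishes. Set $\gamma_1=2\cosh(s/2)\gamma$. Then, with inner products taken over $\pm y>0$,
\[
\Re\la Lf,Af\ra=\la\hat\gamma_1(\Lambda)\p_yf,\p_yf\ra
\pm\la\hat\gamma(\Lambda)Bf,Bf\ra+O(\|f\|\,\|\p_yf\|).
\]
\end{lemma}

\begin{proof}
Integrate by parts. By \eqref{trace} there is no boundary term, and we obtain $\sum_N\Re\la c_NB_Nf,B_NAf\ra$, where
\begin{align*}
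(B_2,c_2)&=(\p_y,1), & (B_1,c_1)&=(|y|^{1/2}\p_y,\pm\mu),\\
(B_0,c_0)&=(\nabla_z,-r), & (B_{-1},c_{-1})&=(B,\mp1).
\end{align*}
We have $B_Ne^{is\Lambda}=e^{Ns/2}e^{is\Lambda}B_N$. Moreover, $\Re\la c_NF,e^{is\Lambda}F\ra$ is even in $s$ for any $F$. So the term with index $N$ equals
\[
\int\gamma(s)\frac{\sinh(Ns/2)}{\sinh(s/2)}\Re\la c_NB_Nf,e^{is\Lambda}B_Nf\ra\,ds .
\]
This vanishes for $N=0$, and gives the two main terms for $N=2$ and $N=-1$. For $N=1$ it is
\[
\int\gamma(s)e^{-s/2}\Re\la\mu\p_yf,e^{is\Lambda}y\p_yf\ra\,ds .
\]
Since $y\p_y=i\Lambda-\frac12$, an integration by parts in $s$ bounds this by $C\|f\|\,\|\p_yf\|$.
\end{proof}

\subsection{Proof of Theorem \ref{LE}}
For part (a), let $\|u\|_R=1$, $f=\chi_hu$ and $f_1=\one_{y>0}[D_y^2,\chi_h]u$. By \eqref{normal} and \eqref{model},
\begin{equation}\label{Lu}
Lf=f_1+O_2(\lambda)\qquad\text{in }y>0 .
\end{equation}
Lemma \ref{edge} gives $\|f_1\|_{(-1/2)}\lesssim\lambda$. We choose $\gamma$ so that $\gamma_1(s)=(1-|s|)_+^2$. Then
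\[
\hat\gamma_1(\sigma)=4(\sigma-\sin\sigma)/\sigma^3\gtrsim\la\sigma\ra^{-2}.
\]
The Fourier transform of $1/\cosh(s/2)$ is positive, so $\hat\gamma\gtrsim\la\sigma\ra^{-2}$ as well. On the support of $f_1$, the function $Af$ depends only on $f$ in $7h\le y\le60h$. Lemma \ref{edge} applies there, and so $|\la Lf,Af\ra|\lesssim\lambda$. By parity, either $f$ or $\p_yf$ vanishes on $y=0$. Lemma \ref{virial} now gives (a).

For part (b), let $\|v\|_F=1$, $f=\chi_hv$ and $f_1=[D_y^2,\chi_h]v$. We have $\|f_1\|\lesssim\lambda^{3/2}$. Applying Lemma \ref{edge} to $v$ and to $\p_yv$ gives
\begin{equation}\label{half}
\|f\|_{(1/2)}\lesssim1,\qquad\|f_1\|_{(-1/2)}\lesssim\lambda,\qquad
\|yD_y^2f\|_{(-1/2)}\lesssim\|D_yf\|_{(1/2)}\lesssim\lambda .
\end{equation}
Let $U=Tf$, where $T$ now acts in $z$ only. From \eqref{model}, Lemma \ref{fbi} and $|y|\lesssim h$ we obtain
\[
(D_y^2+iH_r+r-yk)U=Tf_1+O_2(\lambda),\qquad rU=D_y^2U+O_2(\lambda^{3/2}).
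\]
Substitute $k=\kappa-\mu r-Ch|\zeta|^2$ in the first equation, and use the second for the term $y\mu rU$. This yields
\[
(iH_r+r+D_y^2-y\kappa)U=Tf_1-\mu T(yD_y^2f)+O_2(\lambda)=:-\lambda F,
\]
and $\|F\|_{(-1/2)}\lesssim1$ by \eqref{half}.

Let $\Upsilon_s$ be the flow of the locally Lipschitz field $-\lambda^{-1}H_r$. It preserves both $r$ and Lebesgue measure. Take $C_1$ large, and then $s_0$ so small that, for $|s|\le s_0$, the flow changes $|\zeta|$ by at most a factor $2$ on $|\zeta|\le2C_1\lambda$. For each starting point in this region, the function
\[
(s,\tilde y)\mapsto e^{isr/\lambda}U(\Upsilon_s(z,\zeta),h\tilde y)
\]
solves the equation in Lemma \ref{stark}, with $E=h^3\kappa\circ\Upsilon_s\ge0$ and with the corresponding restriction of $F$ as forcing term. Apply the lemma, square, and integrate over the starting points. We get
\[
\|\la\Lambda\ra^{-3}h\p_yU\|_{L^2(|\zeta|\le C_1\lambda)}\lesssim\|U\|+\|F\|_{(-1/2)}\lesssim1 .
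\]
On $|\zeta|\ge C_1\lambda$ we have $\p_yU=O_2(1)$, by the frequency localization of $f$ in $z$. As $T$ is an isometry, this proves the first bound in (b).

Finally, $Lf=f_1+O_2(\lambda)$, so \eqref{half} gives $|\la Lf,Af\ra_{L^2(y<0)}|\lesssim\lambda$ for the given $\gamma$. Since $\hat\gamma(0)=0$, Lemma \ref{virial} applies on $y<0$. The function $\hat\gamma_1$ is now rapidly decreasing, and therefore
\[
\la\hat\gamma(\Lambda)Bf,Bf\ra_{L^2(y<0)}\lesssim\|\la\Lambda\ra^{-3}\p_yf\|^2+\lambda\lesssim\lambda .
\]
This completes the proof of Theorem \ref{LE}. \qed

\section{The Strichartz estimates}\label{st}

Unless stated otherwise, $(\rho,p,q)$ is a sharp triple with $p<\infty$. Then $q>2$ and $\rho+\frac1q=\frac12+\frac1p$, so
\begin{equation}\label{range}
0<\rho<1-1/q .
\end{equation}
We use the boundaryless estimate of \cite{Sm98,T2,T3} in the following form. Under \eqref{coeff}, for a bounded interval $J$ and with all norms over $J\times\R^n$,
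\begin{equation}\label{free}
\|\la D_x\ra^{-\rho}\nabla f\|_{L^pL^q}\lesssim_J\|\nabla f\|+\|D_\alpha a^{\alpha\beta}D_\beta f\|.
\end{equation}
We also use the space-time Sobolev embeddings
\begin{equation}\label{sob}
\|f\|_{L^pL^q}\lesssim\|f\|_{H^{\rho+1/2}},\qquad
\|\la D_x\ra^{-\rho}\nabla f\|_{L^pL^q}\lesssim\|f\|_{H^{3/2}} .
\end{equation}

Let $\psi$ be a smooth cutoff supported in a small neighborhood of $X_0$, on which $|z_0|<1$, and set $\Psi f=\psi\cdot(f\circ\Phi)$. This operator is bounded on $H^s$ for $0\le s\le2$. The norm $L^pL^q$ always refers to the original coordinates.

The proof rests on two propositions. The first extends a reflected wave so that its error can be tested against free waves, in a way which is square summable in time.

\begin{proposition}\label{extend}
Let $u$ be even or odd in $y$, with Fourier support in $\Gamma_\lambda$ and $\|u\|_R\le1$. Then there is $w\in H^2(\R^{1+n})$, equal to $u$ in $y>0$ and with Fourier support in $|\zeta_0|\approx\lambda$, and there is $e(z_0)\ge0$ with $\int e\lesssim1$, such that
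\begin{equation}\label{size}
\sum_{i\le2}\lambda^{-i}\|\nabla^iw(z_0)\|+\lambda^{-3/2}\|Gw(z_0)\|\lesssim e(z_0)^{1/2}.
\end{equation}
Moreover, for every bounded interval $I$ and every $\lambda$-wave $v$,
\begin{equation}\label{pair}
\Bigl|\int_I\la Gw,v\ra\,dz_0\Bigr|\lesssim\lambda\Bigl(\int_Ie\Bigr)^{1/2}
\Bigl(\|v\|_F+\sup_{z_0}\|v(z_0)\|\Bigr).
\end{equation}
\end{proposition}

The second says that this is enough for the Strichartz estimates.

\begin{proposition}\label{transfer}
The function $w$ of Proposition \ref{extend} satisfies
\[
\|\Psi w^c\|_{L^pL^q}\lesssim\lambda^\rho .
\]
\end{proposition}

We need two auxiliary lemmas. One carries frequency localization back to the original coordinates.

\begin{lemma}\label{back}
There is a space-time multiplier $\Pi_\lambda=\Pi(D_X/\lambda)$, with $\Pi\in C_c^\infty(\R\times(\R^n\setminus0))$, such that every $f$ with Fourier support in $\Gamma_\lambda$ satisfies
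\[
\|(1-\Pi_\lambda)\Psi f\|_{H^s}\lesssim\lambda^{s-1}\|f\|,\qquad0\le s\le2 .
\]
\end{lemma}

\begin{proof}
By \eqref{cone} we can choose $\Pi$ equal to $1$ at all points $d\Phi(X)^T\Xi/\lambda$ with $\Xi\in\Gamma_\lambda$. In the convolution defining $\Pi_\lambda\Psi f(X)$, replace $\psi(X+Y)f(\Phi(X+Y))$ by $\psi(X)f(\Phi(X)+d\Phi(X)Y)$. The resulting integral is exactly $\Psi f(X)$. The error in the replacement is
\[
O\bigl((|Y|+\lambda|Y|^2)\la\lambda Y\ra^{n+2}f^*(\Phi(X))\bigr),
\]
where
\[
f^*=\sup_Y\la\lambda Y\ra^{-n-2}(|f|+\lambda^{-1}|\nabla f|)(\cdot+Y).
\]
As $f$ is a $\lambda$-wave, $\|f^*\|\lesssim\|f\|$. This proves the case $s=0$, using only that $\psi$ is bounded and Lipschitz. Since $\Phi\in C^{2,1}$, the first and second derivatives of $\Psi f$ are sums of terms of the same form, with derivatives of $f$ in place of $f$. This gives $s=1,2$, and we interpolate.
\end{proof}

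The other is the argument of Christ and Kiselev \cite{CK}, in the form of the embedding of $V^2$ into $U^p$ from \cite{KoT}.

\begin{lemma}\label{ck}
Let $s$ be a time coordinate ranging over a compact interval. Let $\|\cdot\|_Y$ be a seminorm which is lower semicontinuous for $L^2$ convergence. Assume that, for some $p_0>2$ and all disjoint intervals $I_i$,
\[
\Bigl\|\sum\one_{I_i}(s)f_i\Bigr\|_Y^{p_0}\le\sum\|f_i\|_Y^{p_0}.
\]
Let $\mathcal S$ be a bounded linear map from a Banach space into $C_sL^2$, with $\|\mathcal S\cc\|_Y\le\|\cc\|$. Suppose that
\[
\|\cc(s)\|\le1,\qquad\|\cc(s)-\cc(s')\|^2\le\int_{s'}^se\quad(s'<s),\qquad\int e\le1 .
\]
Then the function $s\mapsto(\mathcal S\cc(s))(s)$ has $Y$ seminorm $\lesssim1$.
\end{lemma}

\begin{proof}
Take nested partitions into $2^i$ intervals, on each of which $\int e\le2^{-i}$. Let $\cc_i$ be the step function which agrees with $\cc$ at the left endpoints. Then $\cc_i\to\cc$ uniformly, and $\cc_{i+1}-\cc_i$ has $2^{i+1}$ steps of size at most $2^{-i/2}$. Its contribution is $O(2^{i/p_0-i/2})$, which is summable.
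\end{proof}

We deduce the theorems first, and prove the two propositions afterwards.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $f=0$ and $\|u[0]\|_\E=1$. Near $X_0$, write the weak formulation in the coordinates of Lemma \ref{coord}. The Jacobian and the conformal factor are Lipschitz, so they can be absorbed into the test function at the cost of an $L^2$ error. Reflect $u$ in $y$, oddly for the Dirichlet condition and evenly for the Neumann condition. Then multiply by a cutoff which is even in $y$ and equals $1$ on $\Phi(\supp\psi)$. The resulting function $\tilde u$ satisfies
\[
\|\tilde u\|_{H^1}+\|\tilde G\tilde u\|\lesssim1 .
\]

Let $u_\lambda$ be the space-time Littlewood--Paley pieces of $\tilde u$. The commutator of a Lipschitz function with a multiplier of order zero maps $L^2$ to $H^1$, see \cite{CM}. Applying this to sums of the dyadic projections with random signs, we find that
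\[
c_\lambda:=\lambda\|u_\lambda\|_R\qquad\text{satisfies}\qquad\sum c_\lambda^2\lesssim1 .
\]
By \eqref{split}, the low frequencies and $\sum u_\lambda^e$ are bounded in $H^2$, and $\|u_\lambda^c\|_R\lesssim c_\lambda/\lambda$. Let $w_\lambda$ be the extension of $u_\lambda^c$ from Proposition \ref{extend}. By \eqref{size} and \eqref{split}, $\|w_\lambda^e\|_{H^2}\lesssim\lambda^{1/2}c_\lambda$. These functions have $|\zeta_0|\approx\lambda$, so $\sum w_\lambda^e$ is bounded in $H^{3/2}$. By Lemma \ref{back},
\[
\sum_\lambda\|(1-\Pi_\lambda)\Psi w_\lambda^c\|_{H^{3/2}}\lesssim\sum_\lambda\lambda^{-1/2}c_\lambda\lesssim1 .
\]
Thus, on $\R\times M$,
\[
\psi u=u_*+\sum_\lambda\Pi_\lambda\Psi w_\lambda^c,\qquad\|u_*\|_{H^{3/2}(\R^{1+n})}\lesssim1 .
\]
We estimate $u_*$ by \eqref{sob}. For the sum, the Littlewood--Paley inequality in $x$ and Proposition \ref{transfer} give
\[
\Bigl\|\la D_x\ra^{-\rho}\nabla\sum_\lambda\Pi_\lambda\Psi w_\lambda^c\Bigr\|_{L^pL^q}^2
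\lesssim\sum_\lambda\lambda^{2-2\rho}\|\Psi w_\lambda^c\|_{L^pL^q}^2\lesssim\sum_\lambda c_\lambda^2\lesssim1 .
\]

Cover $[0,1]\times\p M$ by finitely many such neighborhoods, and apply \eqref{free} away from the boundary. We conclude that $u$ has an extension to $[0,1]\times\R^n$ whose gradient is bounded in $L^p(\la D_x\ra^\rho L^q)$. Multiplication by $\one_M$ is bounded on $\la D_x\ra^\rho L^q$ in the range \eqref{range}, by \cite{Str67} and duality. This proves the homogeneous estimate for sharp triples with $p<\infty$. The sharp triple with $p=\infty$ is the energy estimate, and Sobolev embedding in $x$ gives the other admissible triples.

Now let $u[0]=0$, and write $\|f\|_*=\|\la D_x\ra^{\rho_2}f\|_{L^{p_2'}L^{q_2'}}$. By density we may assume that $f$ is a step function of $t$ with Schwartz values. For an interval $I\subset[0,1]$, let $u_I$ be the solution with zero data and forcing term $\one_If$. Let $K$ be the least constant such that
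\[
\sup_{0\le t\le1}\|u_I[t]\|_\E\le K\|\one_If\|_*\qquad\text{for all }I .
\]
It is finite for such $f$. Let $\cc(t)\in\E$ be the initial data of the homogeneous solution which has the same Cauchy data as $u_I$ at time $t$. Then $\cc(0)=0$ and
\[
\|\cc(t)-\cc(t')\|_\E\lesssim K\|\one_{I\cap[t',t]}f\|_* .
\]
Since $p_2'<2$, Lemma \ref{ck} applies, with $e$ a normalized multiple of $\one_I\|\la D_x\ra^{\rho_2}f(t)\|_{L^{q_2'}}^{p_2'}$. Together with the homogeneous estimate it gives
\begin{equation}\label{boot}
\|\la D_x\ra^{-\rho_i}\nabla u_I\|_{L^{p_i}L^{q_i}}\lesssim K\|\one_If\|_*,\qquad i=1,2 .
\end{equation}
Inserting the case $i=2$ into \eqref{energy} yields $K^2\lesssim K$, so $K\lesssim1$. The case $i=1$, $I=[0,1]$ of \eqref{boot} is then the desired estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
In the preceding proof, the undifferentiated solution enters only through $cu$ and through its $L^2$ norm near $\p M$. Under \eqref{decay} and for $n\ge3$, Hardy's inequality bounds both by $\|\nabla u\|$. So the proof applies with $\|u[t]\|_\E$ replaced by $\|\nabla u(t)\|$. On frequencies $\lesssim1$, the operator $|D_x|^{-\rho}$ maps $L^2$ to $L^q$ for every admissible triple. By this and its dual, $\la D_x\ra$ may be replaced by $|D_x|$. Hence \eqref{str} holds uniformly on unit time intervals, and \cite[Theorem 5]{MT} applies.
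\end{proof}

\begin{proof}[Proof of Proposition \ref{extend}]
For $\omega\in C_c^\infty(2,3)$ and a function $f$ on $y>0$, define
\[
N_\omega f(y)=\int\omega(\tau)f(-\tau y)\,d\tau,\qquad y<0 .
\]
Up to reflection in $y$, this is the operator $\omega^\flat(\Lambda)$, where
\[
\omega^\flat(\sigma)=\int\omega(\tau)\tau^{i\sigma-1/2}\,d\tau
\]
is a Schwartz function. We have
\begin{equation}\label{rules}
\p_yN_\omega=N_{-\tau\omega}\p_y,\qquad N_\omega y=yN_{-\tau\omega},\qquad
yN_\omega\p_y=N_{\omega'} .
\end{equation}
Fix a real $\omega$ with
\begin{equation}\label{moments}
\int\omega(\tau)(-\tau)^i\,d\tau=1,\qquad i=-1,0,1 .
\end{equation}
Let $f=\chi_hu$, and define $w=u$ for $y\ge0$ and $w=N_\omega f$ for $y<0$. The moments of order $0$ and $1$ make $w$ and $\p_yw$ continuous across $y=0$. Thus $w\in H^2$ and $\|\nabla^iw\|\lesssim\lambda^i$ for $i\le2$. The support in $\zeta_0$ is unchanged, and $w=0$ for $y<-11h$.

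In $y>0$ we have $Gw=O_2(\lambda)$. In $y<0$ we commute $L$ with $N_\omega$, using \eqref{rules}:
\[
Lw=N_\omega Lf+\mu[D_yyD_y,N_\omega]f+F_1+F_2,
\]
where
\begin{align*}
F_1&=D_yN_{\omega_1}D_yf, &\omega_1&=(\tau^{-1}-\tau)\omega,\\
F_2&=B^*N_{\omega_2}Bf, &\omega_2&=(1+\tau)\tau^{-1/2}\omega .
\end{align*}
The moment of order $-1$ in \eqref{moments} produces two cancellations:
\begin{equation}\label{cancel}
\int\omega_1\,d\tau=0,\qquad\omega_2^\flat(0)=0 .
\end{equation}

The first two terms of $Lw$ are $O_2(\lambda)$. For the second, \eqref{rules} shows that $[D_yyD_y,N_\omega]$ has the form $N_{\tilde\omega}\p_y$. For the first, use \eqref{Lu} and write
\[
f_1=-2\p_y\bigl((\p_y\chi_h)u\bigr)+(\p_y^2\chi_h)u .
\]
These functions are supported in $y\approx h$. By the last identity in \eqref{rules}, the outer derivative costs only $h^{-1}$, so $N_\omega f_1=O_2(h^{-2})$.

Next, $F_1$ and $F_2$ are $O_2(\lambda^{3/2})$. For $F_2=|y|N_{(1+\tau)\omega}D_j\kappa^{jl}D_lf$ this follows from $|y|\lesssim h$. For $F_1$, apply Theorem \ref{LE}(a) to $\p_yu$, which is again even or odd:
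\[
\|F_1\|\lesssim\|\la\Lambda\ra^{-1}\p_y(\chi_h\p_yu)\|_{L^2(y>0)}
+\|\p_y((\p_y\chi_h)u)\|\lesssim\lambda^{3/2}.
\]
Consequently $yLw=O_2(\lambda)$ in $y<0$. Extend $F_1$ and $F_2$ by zero to $y>0$. Then \eqref{model} gives
\[
Gw=F_0+F_1+F_2,\qquad F_0=O_2(\lambda).
\]
With norms taken at fixed $z_0$, and with $f$ restricted to $y>0$, set
\begin{multline*}
e=\sum_{i\le2}\lambda^{-2i}\|\nabla^iw\|^2+\lambda^{-2}\|F_0\|^2
+\lambda^{-3}\bigl(\|F_1\|^2+\|F_2\|^2\bigr)\\
+\lambda^{-1}\bigl(\|\la\Lambda\ra^{-1}\p_yf\|^2+\|\la\Lambda\ra^{-1}Bf\|^2\bigr).
\end{multline*}
Then \eqref{size} holds, and $\int e\lesssim1$ by Theorem \ref{LE}(a).

To prove \eqref{pair}, normalize its last factor to be $1$ and write $e_I=\int_Ie$. The contribution of $F_0$ is immediate. In the other two terms we may replace $v$ by $v_1=\chi_hv$. By \eqref{cancel}, $N_{\omega_1}D_yf$ vanishes on $y=0$, so we can integrate by parts in $y$. Theorem \ref{LE}(b) gives
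\[
\Bigl|\int_I\la F_1,v_1\ra\Bigr|\le
\|\la\Lambda\ra^3N_{\omega_1}\p_yf\|_{L^2(z_0\in I)}\,
\|\la\Lambda\ra^{-3}\p_yv_1\|_{L^2(y<0)}\lesssim\lambda e_I^{1/2}.
\]

As $B$ contains a time derivative, for $F_2$ we first replace $\one_I$ by
\[
\beta_I(z_0)=\min\bigl(1,\lambda\operatorname{dist}(z_0,\R\setminus I)\bigr).
\]
The two differ on a subset of $I$ of measure at most $2/\lambda$, so the error is at most $C\lambda^{-1/2}\|F_2\|_{L^2(z_0\in I)}\lesssim\lambda e_I^{1/2}$. Now integrate by parts in $z$. The term in which the derivative falls on $\beta_I$ is bounded by
\[
Ch\|\beta_I'\|_{L^2}\|\nabla_zf\|_{L^2(z_0\in I)}\lesssim\lambda e_I^{1/2}.
\]
The remaining term is at most
\[
\|\la\Lambda\ra^{-1}Bf\|_{L^2(z_0\in I)}\,\|\hat\gamma(\Lambda)^{1/2}Bv_1\|_{L^2(y<0)},
\qquad\hat\gamma(\sigma)=\la\sigma\ra^2|\omega_2^\flat(\sigma)|^2 .
\]
Here $\gamma$ is real, even and in $C_c^\infty$, because $\omega_2^\flat$ is the Fourier transform of the real test function $e^{s/2}\omega_2(e^s)$. By \eqref{cancel}, $\hat\gamma(0)=0$. So Theorem \ref{LE}(b) bounds this term by $C\lambda e_I^{1/2}$ as well.
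\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
In this proof the evolution variable is $z_0$. The Cauchy problem for $G$ is well posed in $H^1\times L^2$ and, by duality, in $L^2\times H^{-1}$.

We begin with a remark on free solutions. Let $S$ be a real smooth multiplier which localizes to frequencies $\approx\lambda$ in $(z_1,\dots,z_{n-1},y)$. Let $\beta(z_0)$ be a bump function equal to $1$ on $[-1,1]$. Suppose that $Gv=0$ and that $\|v[0]\|_{H^s\times H^{s-1}}\le\lambda^s$, where $s=0$ or $s=1$. We claim that $V=\beta Sv$ satisfies
\begin{equation}\label{V}
\|V^c\|_F+\sup_{z_0}\|V^c(z_0)\|+\lambda^{-1}\|V^e\|_{H^2}\lesssim1 .
\end{equation}
To see this, divide the equation by $g^{00}$ and commute with $S$. The commutator of $S$ with a $W^{2,\infty}$ function has norm $O(\lambda^{1-s})$ from $H^{s-2}$ to $L^2$. The same bound holds from $H^{s-1}$ to $L^2$ for a $W^{1,\infty}$ function. Hence $\|GV\|\lesssim\lambda$. Using the equation for $\p_{z_0}^2V$, we also have $\|V\|_{H^2}\lesssim\lambda^2$, and $\sup\|V(z_0)\|\lesssim1$. Now \eqref{split} gives \eqref{V}.

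It follows that
\begin{equation}\label{atom}
\|\Psi Sv\|_{L^pL^q}\lesssim\lambda^{\rho-1}\|v[0]\|_{H^1\times L^2}
\qquad\text{if }Gv=0 .
\end{equation}
Indeed, take $s=1$ above. By Lemma \ref{coord}(i) and \eqref{free}, $\|\la D_x\ra^{-\rho}\nabla\Psi V^c\|_{L^pL^q}\lesssim\lambda$, and so $\|\Pi_\lambda\Psi V^c\|_{L^pL^q}\lesssim\lambda^\rho$. The remaining terms $(1-\Pi_\lambda)\Psi V^c$ and $\Psi V^e$ are $O(\lambda^{\rho-1/2})$ in $H^{\rho+1/2}$, by Lemma \ref{back} and \eqref{V}. They are handled by \eqref{sob}.

Now choose $S$ with $Sw^c=w^c$, and let $W=Sw$. Let $I\subset[-1,1]$, and let $v$ be as above with $s=0$. Then
\[
\int_I\la GW,v\ra=\int_I\la Gw,V^c\ra+\int_I\la Gw,V^e\ra+\int_I\la[G,S]w,v\ra .
\]
For the first term we use \eqref{pair}. For the second we use \eqref{size} and $\|V^e\|\lesssim\lambda^{-1}$. For the third we use \eqref{size} and the fixed time version of \eqref{comm}. Each term is $O(\lambda e_I^{1/2})$.

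Let $\cc(s)\in H^1\times L^2$ be the data at $z_0=0$ of the free solution which has the same Cauchy data as $W$ at $z_0=s$. By Green's formula, $\int_{s'}^s\la GW,v\ra$ is the conserved pairing of $\cc(s)-\cc(s')$ with $v[0]$. This pairing puts $H^1\times L^2$ and $L^2\times H^{-1}$ in duality. We arrive at the $2$-variation bound
\[
\|\cc(s)-\cc(s')\|_{H^1\times L^2}^2\lesssim\lambda^2\int_{s'}^se,\qquad-1\le s'<s\le1 .
\]
By \eqref{size}, $\|\cc(s)\|_{H^1\times L^2}\lesssim\lambda$ for some $s\in[-1,1]$, and therefore for all.

We apply Lemma \ref{ck} with $\|f\|_Y=\|\Psi f\|_{L^pL^q}$ and $p_0=\min(p,q)>2$. By Minkowski's inequality in $L^{p/p_0}L^{q/p_0}$, its hypothesis holds for arbitrary disjointly supported functions. So it does not matter that $z_0$ differs from $t$. The operator $\mathcal S$ sends $v[0]$ to $\tilde Sv$, where $\tilde S$ is a multiplier like $S$ with $\tilde SS=S$. Then $W(s)=(\mathcal S\cc(s))(s)$, and \eqref{atom} for $\tilde S$ gives
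\[
\|\Psi W\|_{L^pL^q}\lesssim\lambda^{\rho}.
\]
Finally, $w^c=W-Sw^e$. By \eqref{split} and \eqref{size},
\[
\|Sw^e\|_{H^{\rho+1/2}}\lesssim\lambda^{\rho-3/2}\|w^e\|_{H^2}\lesssim\lambda^\rho,
\]
and \eqref{sob} completes the proof.
\end{proof}

\end{document}
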